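# Branch groups with Kazhdan's property (T)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct branch groups with property (T), answering a question of Bartholdi, Grigorchuk and Šunić. One example is a regular branch group generated by an explicit finite automaton. Another is a torsion group. We also show that every countable residually finite group embeds in a just-infinite branch group with property (T), and that an infinite residually finite Kazhdan group can have the same profinite completion as a finitely generated residually finite amenable group.

## 1. Introduction

A level-transitive group of automorphisms of a spherically homogeneous rooted tree is a *branch group* if the rigid stabilizer of every level has finite index. Just-infinite branch groups form one of the three classes in Wilson's classification of just-infinite groups (see [Gr]). In their list of open problems, Bartholdi, Grigorchuk and Šunić [BGS] asked whether a branch group can have Kazhdan's property (T).

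### Previous results

Several weaker properties are known to occur among finitely generated branch groups.

* Sidki and Wilson [SW] constructed non-amenable examples. Kionke and Schesler [KS2] embedded every finitely generated residually finite group in a finitely generated perfect branch group, preserving torsion. This gave non-amenable torsion branch groups.
* Delzant and Grigorchuk [DG] determined which finitely generated branch groups have Serre's property (FA). Matte Bon, Nekrashevych and Zheng [MNZ] found one with the stronger property FW. Their example is amenable, so it does not have (T).
* Rozenman, Shalev and Wigderson [RSW] found expanding generating sets of bounded size in finite iterated wreath products of alternating groups.

Property (T) is known in neighbouring classes. It holds for some linear automaton groups [GM], for some hereditarily just-infinite torsion groups [EJ2], and for higher Brin–Thompson groups [FSS]. None of these is a branch group.

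### New results

Write $\mathrm{ASL}_n(\mathbb F_p)=\mathbb F_p^n\rtimes \mathrm{SL}_n(\mathbb F_p)$.

**Theorem A.** *For every prime $p\ge 11$ there is a group $\Gamma$, generated by a finite automaton over the alphabet $\mathbb F_p^4$, which has property (T) and satisfies*
$$\Gamma=\Gamma\wr_{\mathbb F_p^4}\mathrm{ASL}_4(\mathbb F_p).$$
*It is a just-infinite regular branch group.*

**Theorem B.** *There is a just-infinite torsion branch group $\Lambda$ with property (T).*

**Theorem C.** *Every countable residually finite group $G$ embeds in a just-infinite branch group $\Gamma_G$ with property (T). One can arrange that $\Lambda\le\Gamma_G$ and that this inclusion induces an isomorphism of profinite completions.*

**Corollary D.** *There are two finitely generated, just-infinite, residually finite groups with isomorphic profinite completions, one amenable and the other with property (T).*

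Kionke and Schesler showed that amenability is not a profinite property [KS1]. They later obtained an amenable group and a group with the weaker property $(\tau)$ having the same completion [KS3]. Their isomorphism is induced by an inclusion, which we do not claim in Corollary D.

The proof of Theorem B also has a ring-theoretic consequence.

**Corollary E.** *For every prime $p$ there is a finitely generated simple algebraic $\mathbb F_p$-algebra that is infinite-dimensional over its centre.*

Bell and Small [BS] constructed finitely generated infinite-dimensional algebraic algebras that are primitive. A recent preprint [O] gives a division ring counterexample to Kurosh's problem in characteristic zero. Over a finite field no division ring can serve, by Jacobson's commutativity theorem.

### Method

The construction in [KS2] stores generators of infinitely many finite groups along a ray, in finitely many *directed* elements. Commutators extract them again and give an exact wreath recursion. To obtain torsion, the marked points of each alphabet are put in general position, which is possible because the alphabet is much larger than the order of any single element acting on it. This argument builds on [P].

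Those groups act amenably on infinite orbits in the boundary of the tree, so they never have (T). We therefore apply the same idea to linear operators. Marked points become rank-one idempotents, and the order of an element becomes the degree of its minimal polynomial. Linear analogues of directed elements also occur in [Ba, KS3].

We use these operators as coefficients of elementary transformations of a space $V^4$, and add one bilinear operation. The bilinear operation lets commutators cut a generator down to a single subtree. Property (T) then follows from the angle method [DJ, EJ1], in the form used for polynomial automorphisms by Caprace–Kassabov [CK] and Bartholdi–Kassabov [BK]. Section 3 is a special case of their method, and we include its short proof.

## 2. The groups

Fix a prime $p$ and put $F=\mathbb F_p$. Maps compose from right to left, and $[g,h]=ghg^{-1}h^{-1}$.

Let $V=\prod_{k\ge1}V_k$, where the $V_k$ are non-zero finite-dimensional $F$-vector spaces. Write $v[k]$ for the $k$-th component of $v\in V$. Let $Q_k\colon V\to V$ replace the first $k$ components by zero, so that $Q_0=1$. A map between powers of $V$ is *causal* if, for every $k$, the first $k$ components of its value depend only on the first $k$ components of its arguments.

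Let $T$ be the rooted tree with alphabets $X_k=V_k^4$. Its $k$-th level is $\mathcal L_k=X_1\times\dots\times X_k$. Its boundary is $V^4$, whose points we write as $x=(x_1,x_2,x_3,x_4)$. The automorphisms of $T$ are the causal bijections of $V^4$.

For a causal map $f\colon V^4\to V$, let $E_i(f)$ replace $x_i$ by $x_i+f(x)$ and leave the other coordinates unchanged. If $f$ does not depend on $x_i$, then $E_i(f)\in\operatorname{Aut}T$ and $E_i(f)^p=1$.

**Definition.** Let $\Omega$ be a finite set consisting of vectors $c\in V$, causal linear maps $r\colon V\to V$, and causal bilinear maps $\beta\colon V\times V\to V$. Let $\Gamma(\Omega)\le\operatorname{Aut}T$ be generated by
$$E_i(x_j),\qquad E_i(c),\qquad E_i(rx_j),\qquad E_i(\beta(x_j,x_l)),$$
where $c,r,\beta\in\Omega$ and $i,j,l$ are distinct.

We use three rules.

**Symmetry.** The elements $E_i(x_j)$ generate $\mathrm{SL}_4(F)$. If $E_i(f(x_j,x_l))\in\Gamma(\Omega)$ for one triple of distinct indices, then this holds for every such triple. To see this, conjugate by a permutation matrix, placing a sign on the unused coordinate if necessary.

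**Commutators.** Let $i\ne m$. Let $r$ be a linear map $V\to V$, possibly depending on $x$. If $r$ and $f$ depend on neither $x_i$ nor $x_m$, direct calculation gives
$$[E_i(rx_m),E_m(f)]=E_i(rf).\tag{1}$$
Taking $r=1$ shows that every generator is a commutator, so $\Gamma(\Omega)$ is perfect. Formula (1) also shows that $\Gamma(\Omega)$ contains $E_i(rx_j)$ and $E_i(rc)$ for every vector $c\in\Omega$ and every $r$ in the unital algebra generated by the linear maps in $\Omega$.

**Substitution.** Let $\beta\in\Omega$ be bilinear. Applying (1) with $r=\beta(\,\cdot\,,x_2)$, and then symmetry, gives
$$E_3(f(x_4))\in\Gamma(\Omega)\quad\Longrightarrow\quad E_1\bigl(\beta(f(x_3),x_2)\bigr)\in\Gamma(\Omega).\tag{2}$$

## 3. Property (T)

For a finite group $H$ acting unitarily, let $P_H$ be the orthogonal projection onto its fixed vectors, and put $D_H=1-P_H$.

**Lemma 1** (cf. [EJ1]). *Let $N=\langle H,K\rangle$ be a finite $p$-group in which $[H,K]$ is central. In every unitary representation of $N$,*
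$$D_HD_K+D_KD_H\ \ge\ -p^{-1/2}(D_H+D_K).$$

*Proof.* We may assume that the representation is irreducible. Then $[H,K]$ acts by a character $\zeta$. If $\zeta$ is trivial, the two projections commute and the left side is non-negative.

Otherwise $K_0=\{k\in K:\zeta([h,k])=1\text{ for all }h\in H\}$ is a proper subgroup of $K$, so it has index at least $p$. For $h\in H$ and $k\in K$,
$$P_HkP_H=P_HhkP_H=\zeta([h,k])\,P_HkP_H.$$
Thus $P_HkP_H=0$ for $k\notin K_0$. Averaging over $K$ gives $\|P_KP_H\|^2\le1/p$.

Two orthogonal projections on a finite-dimensional space split it into orthogonal irreducible blocks of dimension one or two. On a one-dimensional block, $D_H+D_K$ is $0$, $1$ or $2$. On a two-dimensional block its eigenvalues are $1\pm\cos\theta$, where $\cos\theta\le\|P_KP_H\|\le p^{-1/2}$. Hence $(D_H+D_K)^2\ge(1-p^{-1/2})(D_H+D_K)$, which is the assertion. ∎

**Proposition 2.** *If $p\ge11$, then $\Gamma(\Omega)$ has property (T).*

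*Proof.* Let $H_1$ consist of the maps $E_1(f)$, where $f=f(x_2,x_3)$ lies in the $F$-span of $x_2$ and of the functions $c$, $rx_2$, $\beta(x_2,x_3)$ coming from $\Omega$. Put
$$H_2=\langle E_2(x_3)\rangle,\qquad H_3=\langle E_3(x_4)\rangle,\qquad H_4=\langle E_4(x_1)\rangle.$$
These four groups are finite elementary abelian $p$-groups. By (1), the group they generate contains $\mathrm{SL}_4(F)$. By symmetry it is therefore $\Gamma(\Omega)$.

We check that Lemma 1 applies to each pair. The groups $H_2,H_4$ commute, and the pairs $H_2,H_3$ and $H_3,H_4$ generate Heisenberg groups. For $E_1(f)\in H_1$ and $a\in F$,
$$\begin{aligned}
[E_1(f),E_2(ax_3)]&=E_1\bigl(f(x_2,x_3)-f(x_2-ax_3,x_3)\bigr),\\
[E_1(f),E_3(ax_4)]&=E_1\bigl(f(x_2,x_3)-f(x_2,x_3-ax_4)\bigr),\\
[E_4(ax_1),E_1(f)]&=E_4\bigl(af(x_2,x_3)\bigr).
\end{aligned}$$
The function $f$ is affine in each variable separately. So the first difference depends only on $x_3$, and the second only on $x_2,x_4$. In each line, the commutator therefore commutes with both groups concerned. Every pair thus generates a finite $p$-group of class at most two.

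In a unitary representation of $\Gamma(\Omega)$, put $\Delta=\sum_{i=1}^4D_{H_i}$. Summing Lemma 1 over the six pairs gives
$$\Delta^2\ge(1-3/\sqrt p\,)\Delta.$$
The constant is positive, so $0$ is not an accumulation point of the spectrum of $\Delta$. If there are almost invariant vectors, then $0$ lies in the spectrum and is therefore an eigenvalue. The kernel of $\Delta$ consists of invariant vectors. ∎

## 4. A criterion for branching

Let $T_k$ be the tree with alphabets $X_{k+1},X_{k+2},\dots$. For $u\in\mathcal L_k$, the *section* $g|_u\in\operatorname{Aut}T_k$ is defined by $g(uw)=g(u)\,g|_u(w)$. For $h\in\operatorname{Aut}T_k$, let $u*h$ act as $h$ below $u$ and trivially elsewhere.

For $G\le\operatorname{Aut}T$, let $W_k(G)$ be the permutation group induced on $\mathcal L_k$. Call $G$ *layered* if for every $k$ there is $G_k\le\operatorname{Aut}T_k$ such that $G=G_k\wr_{\mathcal L_k}W_k(G)$ as a subgroup of $\operatorname{Aut}T$.

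The following lemma is standard; see [Gr].

**Lemma 3.** *A perfect, level-transitive, layered group $G$ is a just-infinite branch group, and $\widehat G=\varprojlim W_k(G)$.*

*Proof.* The stabilizer of level $k$ is $G_k^{\mathcal L_k}$, which is also the rigid stabilizer of that level. So $G$ is branch. Multiplying the sections at level $k$ defines a homomorphism of $G$ onto the abelianization of $G_k$. Hence $G_k$ is perfect.

Let $1\ne N\trianglelefteq G$, and choose $g\in N$ moving some $u\in\mathcal L_k$. For $a,b\in u*G_k$ we have $[a,b]=[[a,g],b]\in N$. Thus $N$ contains $u*G_k$, and by transitivity it contains the stabilizer of level $k$. The remaining assertions follow. ∎

**Proposition 4.** *Suppose that $\Gamma=\Gamma(\Omega)$ is level-transitive and contains*
$$E_1(Q_kx_2)\quad\text{and}\quad E_1\bigl(\lambda(x_3[k])\,Q_kx_2\bigr)\qquad\text{for all }k\ge1,\ \lambda\in V_k^*.\tag{3}$$
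*Then $\Gamma$ is layered, and $\Gamma_k$ is generated by the sections of the generators at level $k$. In particular, Lemma 3 applies to $\Gamma$.*

*Proof.* Fix $k$, and regard functions $\chi\colon\mathcal L_k\to F$ as functions on $V^4$. If $f$ is causal and independent of $x_i$, then $E_i(\chi Q_kf)$ is an automorphism fixing level $k$. Below each vertex of that level, $\chi$ is constant. Applying (1) below each vertex separately gives
$$[E_i(\chi Q_kx_m),E_m(\chi'Q_kf)]=E_i(\chi\chi'Q_kf)\tag{4}$$
whenever $f$ is independent of $x_i$ and $x_m$. Here $\chi$ and $\chi'$ are arbitrary.

For $i\ne j$ let
$$\mathcal B_{ij}=\{\chi:E_i(\chi Q_kx_j)\in\Gamma\}.$$
These are additive groups containing $1$. By (4), $\mathcal B_{im}\mathcal B_{mj}\subseteq\mathcal B_{ij}$ for distinct $i,m,j$. In particular $\mathcal B_{im}\subseteq\mathcal B_{ij}$ and $\mathcal B_{mj}\subseteq\mathcal B_{ij}$. So all the $\mathcal B_{ij}$ equal a single ring $\mathcal B$.

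For $n\le k$ and $\lambda\in V_n^*$, the group $\Gamma$ contains
$$[E_1(\lambda(x_3[n])Q_nx_4),\,E_4(Q_kx_2)]=E_1(\lambda(x_3[n])Q_kx_2).$$
By symmetry and additivity, $\mathcal B$ contains all linear functions on the finite vector space $\mathcal L_k$. Every function on that space is a polynomial, so $\mathcal B=F^{\mathcal L_k}$.

Now let $g=E_i(f)$ be a generator. Choose $m\ne i$ such that $f$ is independent of $x_m$. Then
$$E_m(Q_kf)=[E_m(Q_kx_i),E_i(f)]\in\Gamma.$$
Apply (4) with $\chi'=1$ and with $\chi$ the indicator function of a vertex $u$. We obtain
$$u*(g|_u)=E_i(\chi Q_kf)\in\Gamma.$$

Write $g=\bar g\prod_{u\in\mathcal L_k}u*(g|_u)$, where $\bar g$ has trivial sections at level $k$. Then $\bar g\in\Gamma$. The elements $\bar g$ generate a copy of $W_k(\Gamma)$, which is transitive on $\mathcal L_k$. Conjugating by this copy gives $v*(g|_u)\in\Gamma$ for all $u,v\in\mathcal L_k$. So $\Gamma$ contains $\Gamma_k\wr W_k(\Gamma)$. Conversely, this wreath product contains every generator of $\Gamma$. ∎

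## 5. The automaton group

**Proof of Theorem A.** Take $V_k=F$ for all $k$. Let $e_k\in V$ be the $k$-th unit vector. Define
$$Sy=(0,y[1],y[2],\dots),\qquad \beta(y,z)[k]=\bigl(y[1]+\dots+y[k-1]\bigr)\,z[k].$$
Put $\Gamma=\Gamma(\{e_1,S,\beta\})$. It has property (T) by Proposition 2.

Since $e_k=S^{k-1}e_1$, the group contains all translations $E_i(e_k)$. It is therefore level-transitive.

We have $\beta(e_k,z)=Q_kz$, so (2) gives $E_1(Q_kx_2)\in\Gamma$. Consequently $\Gamma$ contains
$$E_3\bigl((Q_{k-1}-Q_k)x_4\bigr)=E_3(x_4[k]\,e_k).$$
A second application of (2) gives $E_1(x_3[k]\,Q_kx_2)\in\Gamma$. Thus (3) holds, and Proposition 4 applies.

The sections of the generators at $u=(u_1,\dots,u_4)\in F^4$ are
$$\begin{aligned}
E_i(x_j)|_u&=E_i(x_j), & E_i(Sx_j)|_u&=E_i(Sx_j+u_je_1),\\
E_i(e_1)|_u&=1, & E_i(\beta(x_j,x_l))|_u&=E_i(\beta(x_j,x_l)+u_jx_l).
\end{aligned}$$
These sections generate $\Gamma$, so $\Gamma_1=\Gamma$. The generators involving $S$ or $\beta$ fix the first level, and the others induce $\mathrm{ASL}_4(F)$. Hence $\Gamma=\Gamma\wr\mathrm{ASL}_4(F)$.

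Finally, consider the elements $E_i(f)$ with $f$ in the span of $e_1,x_j,x_l,Sx_j,\beta(x_j,x_l)$, for distinct $i,j,l$. They form a finite generating set that is closed under taking sections. So they are the states of a finite automaton generating $\Gamma$. ∎

**Proof of Corollary D.** We compare $\Gamma$ with a group of the type introduced by Neumann [N]; see also [KS2, Section 2].

Let $A=\mathrm{ASL}_4(F)$ act on the first letter only, and fix $0\ne\alpha\in F^4$. For $a\in A$, let $\tilde a$ fix the first level, with section $\tilde a$ at $0$, section $a$ at $\alpha$, and trivial sections elsewhere. Put $\Theta=\langle A,\tilde A\rangle$. Since $A$ is perfect, so is $\Theta$.

Choose $h\in A$ fixing $0$ and moving $\alpha$. Then $[h\tilde ah^{-1},\tilde b]=0*[\tilde a,\tilde b]$. It follows that $\Theta$ contains $0*\tilde A$, and hence also $\alpha*A$. Transitivity of $A$ gives $\Theta=\Theta\wr A$.

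By Lemma 3, both $\widehat\Theta$ and $\widehat\Gamma$ are the infinitely iterated wreath product of $A$. The generators of $\Theta$ are finite-state and have at most two non-trivial sections on each level. Every group generated by such bounded automata is amenable [BKN]. ∎

## 6. Directed linear operators

In this section and the next, $p$ is any prime.

### Matrices with small minimal polynomials

For $L\ge2$, let $U(L)$ be the $F$-vector space with basis $\{0,\dots,L\}^2$. Define five operators as follows, sending all unmentioned basis vectors to zero.

* The operators $b_1,b_2$ send $(m,n)$ to $(m+1,n)$ when $m<L$ is even, respectively odd.
* The operators $b_3,b_4$ send $(m,n)$ to $(m,n+1)$ when $n<L$ is even, respectively odd.
* The operator $b_5$ sends $(L,L)$ to $(0,0)$.

Each $b_s$ has square zero. Every product of $2L+1$ factors from $b_1,\dots,b_4$ vanishes. The operator
$$(b_1+b_2)^m(b_3+b_4)^n\,b_5\,(b_1+b_2)^{L-m'}(b_3+b_4)^{L-n'}$$
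is the matrix unit sending $(m',n')$ to $(m,n)$. So the $b_s$ generate $\operatorname{End}U(L)$, even as a non-unital algebra.

The dimension of $U(L)$ is quadratic in $L$. In contrast, minimal polynomials of fixed expressions in the $b_s$ have degree at most linear in $L$.

**Lemma 5.** *Fix a square matrix of non-commutative polynomials in five variables. Let $A$ be its value at $b_1,\dots,b_5\in\operatorname{End}U(L)$. The minimal polynomial of $A$ has degree at most $CL$, where $C$ is independent of $L$.*

*Proof.* Let $h$ be the size of the matrix. Write $A=A'+A''$, where $A'$ collects the monomials not involving $b_5$. Since $b_5$ has rank one, the rank of $A''$ is bounded by a constant $\rho$ independent of $L$.

Let $\chi$ be the characteristic polynomial of the $h\times h$ matrix of constant terms. The entries of $\chi(A')$ lie in the non-unital algebra generated by $b_1,\dots,b_4$. Thus $A'$ is annihilated by $\chi^{2L+1}$, which has degree $d=h(2L+1)$.

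The subspace $Y=\sum_{n<d}(A')^n\operatorname{im}A''$ has dimension at most $\rho d$. It is invariant under both $A'$ and $A$, and these operators agree modulo $Y$. Hence the minimal polynomial of $A$ has degree at most $d+\rho d$. ∎

### The construction

A *marking* of a vector space consists of vectors $u_0,\dots,u_7$ and functionals $\varphi_0,\dots,\varphi_7$ with $\varphi_s(u_{s'})=\delta_{ss'}$. The operators $\pi_s\colon v\mapsto\varphi_s(v)u_s$ are then pairwise orthogonal rank-one idempotents.

At each stage $n\ge1$ we choose an integer $L_n\ge2$ and a marking of $U_n=U(L_n)$. We denote its data by $u_{n,s},\varphi_{n,s},\pi_{n,s}$. For now these choices are arbitrary. Put
$$V_k=U_1\otimes\dots\otimes U_k,\qquad o_k=\pi_{1,0}\otimes\dots\otimes\pi_{k,0},\qquad \lambda_k=\varphi_{1,7}\otimes\dots\otimes\varphi_{k,7},$$
with $o_0=1$. For $a\in\operatorname{End}V_n$, let $\langle a\rangle_n$ be the operator on $V$ that acts as $a\otimes1$ on $V_k$ for $k\ge n$, and as zero for $k<n$.

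Let $\Omega$ consist of the vector $c$ with $c[k]=u_{1,0}\otimes\dots\otimes u_{k,0}$, the linear maps
$$a_s=\langle b_s\rangle_1,\qquad d_s=\sum_{n\ge1}\langle o_{n-1}\otimes\pi_{n,s}\otimes b_s\rangle_{n+1}\qquad(1\le s\le5),\tag{5}$$
and the bilinear map $\beta(y,z)=\beta_yz$, where
$$\beta_y=\sum_{n\ge2}\lambda_{n-1}(y[n-1])\,\langle o_{n-1}\otimes\pi_{n,6}\rangle_n.\tag{6}$$
The sums are finite on each $V_k$, and the maps are causal. The $a_s$ and $d_s$ are the analogues of rooted and directed automorphisms.

Put $\Lambda=\Gamma(\Omega)$. The action of its generators on $\mathcal L_k$ depends only on the first $k$ stages. Let $R$ be the unital algebra generated by the $a_s$ and $d_s$, and put $R_n=\{\langle a\rangle_n:a\in\operatorname{End}V_n\}$. This is a full matrix algebra with identity $Q_{n-1}$.

**Lemma 6.** *The algebra $R$ contains every $R_n$, and $\Lambda$ satisfies the hypotheses of Proposition 4.*

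*Proof.* The $a_s$ generate $R_1$. Suppose $R_n\subseteq R$. By orthogonality of the idempotents, $R$ contains
$$\langle o_{n-1}\otimes\pi_{n,s}\rangle_n\,d_s=\langle o_{n-1}\otimes\pi_{n,s}\otimes b_s\rangle_{n+1}.$$
Multiplying on both sides by $R_n$ and taking sums gives $\langle a\otimes b_s\rangle_{n+1}\in R$ for every $a\in\operatorname{End}V_n$. These elements generate $R_{n+1}$, which completes the induction.

In particular $Q_k\in R$, so $E_1(Q_kx_2)\in\Lambda$. Also $R$ contains $(Q_{k-1}-Q_k)R_k$, which is $\operatorname{End}V_k$ acting on the $k$-th component and killing all others. Since $c[k]\neq0$, the group $\Lambda$ contains all translations by finitely supported vectors. It is therefore level-transitive.

Given $\lambda\in V_k^*$, choose $r\in\operatorname{End}V_k\subseteq R$ with $\lambda_k\circ r=\lambda$. Then
$$\beta_{ry}=\lambda(y[k])\,e,\qquad\text{where } e=\langle o_k\otimes\pi_{k+1,6}\rangle_{k+1}\ne0.$$
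Consider the set
$$\{a\in R_{k+1}:E_1(\lambda(x_3[k])\,ax_2)\in\Lambda\}.$$
By (2), it contains $e$. By symmetry and (1), with $m=4$, it is a two-sided ideal of $R_{k+1}$. So it contains the identity $Q_k$ of this simple algebra, which proves (3). ∎

## 7. General position gives torsion

The generators of $\Lambda$ are indexed by a finite set that does not depend on the choices. We can therefore speak of a word in the generators before all choices have been made.

**Proposition 7.** *Let $j\ge2$, suppose that stages $1,\dots,j-1$ have been chosen, and let $\gamma=g_\ell\cdots g_1$ be a non-empty word in the generators. One can choose stage $j$ so that $\gamma$ has finite order, whatever choices are made later.*

*Proof.* **Step 1: matrices along a trajectory.** Extend the sequence $g_t$ periodically. For $x\in V^4$, put $x(0)=x$ and $x(t)=g_t\,x(t-1)$. Append a constant fifth coordinate equal to $c$. Then
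$$x(t)=M_t\,x(t-1),\qquad M_t=1+\varepsilon_t\otimes m_t.$$
Here $\varepsilon_t$ is an off-diagonal $5\times5$ matrix unit. The operator $m_t$ is $1$, $a_s$, $d_s$, or $\beta_y$ with $y$ a coordinate of $x(t-1)$. The operators $M_t$ depend on $x$, and they preserve each $V_k^5$.

Put $N_0=\ell\cdot|\mathcal L_{j-1}|!$. The first $j-1$ components of $x(t)$ are $N_0$-periodic in $t$. They are determined by the earlier stages and by the vertex $v\in\mathcal L_{j-1}$ above $x$.

Put $H=F^5\otimes V_{j-1}$. For $k\ge j$ write
$$V_k^5=H\otimes U_j\otimes U',\qquad U'=U_{j+1}\otimes\dots\otimes U_k,$$
with $U'=F$ if $k=j$. Abbreviate $\pi_{j,s}$ to $\pi_s$. Separating the terms with $n<j$ in (5) and (6) from the others gives, on $V_k^5$,
$$M_t=A_t\otimes1+\sum_{s=0}^6C_t\otimes\pi_s\otimes z_{t,s},\qquad C_t=\varepsilon_t\otimes o_{j-1}.\tag{7}$$
If $m_t$ is $1$ or $a_s$, all the $z_{t,s}$ are zero. This decomposition has two properties.

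**(a)** The operator $A_t$ is the value at $b_1,\dots,b_5\in\operatorname{End}U_j$ of a square matrix of polynomials of degree at most one. That matrix has size $\dim H$ and depends only on the earlier stages, on $v$, and on $t$ modulo $N_0$. Moreover $A_t$ is invertible, because $\varepsilon_t^2=0$.

**(b)** For each $s$, all the $z_{t,s}$ lie in a commutative unital algebra $Z_s\subseteq\operatorname{End}U'$ satisfying the identity $z^{p^2}=z^p$.

Property (a) is read off from (5) and (6). For (b), the terms with $n=j$ give multiples of $b_s\otimes1$ when $1\le s\le5$ (or zero if $k=j$), and scalars when $s=6$. The terms with $n>j$ contribute only to $s=0$. They give linear combinations of the operators
$$\pi_{j+1,0}\otimes\dots\otimes\pi_{n-1,0}\otimes\pi_{n,s'}\otimes b_{s'}\otimes1\quad(1\le s'\le5),$$
$$\pi_{j+1,0}\otimes\dots\otimes\pi_{n-1,0}\otimes\pi_{n,6}\otimes1.$$
Any two distinct operators in this list have product zero, and each is idempotent or has square zero. So in every case we can take $Z_s$ to be commutative and spanned by idempotents and elements of square zero. Additivity of the Frobenius map gives the identity in (b).

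**Step 2: choice of the marking.** For $t\ge t'\ge0$ put $A_{t,t'}=A_t\cdots A_{t'+1}$, with $A_{t,t}=1$. Regard these operators as block matrices with entries in $\operatorname{End}U_j$. Let $\mathcal E\subseteq\operatorname{End}U_j$ be the span of all their entries, over all $t,t'$ and all $v\in\mathcal L_{j-1}$. This space contains $1$. By (a), it depends only on $L_j$ and the earlier stages.

By periodicity, every $A_{t,t'}$ has one of the forms
$$A_{a,a'}\qquad\text{or}\qquad A_{a,0}\,(A_{N_0,0})^n\,A_{N_0,a'},$$
with $0\le a,a'\le N_0$ and $n\ge0$. By Lemma 5, the powers of $A_{N_0,0}$ span a space of dimension $O(L_j)$. The numbers $N_0$, $\dim H$ and $|\mathcal L_{j-1}|$ do not depend on $L_j$. Hence $\dim\mathcal E=O(L_j)$, and we can choose $L_j$ so large that
$$\dim U_j=(L_j+1)^2>14\dim\mathcal E.$$

We now choose $(u_s,\varphi_s)$ successively for $s=0,\dots,7$. Put
$$K=\{u\in U_j:\varphi_{s'}(\mathcal Eu)=0\text{ for all }s'<s\},\qquad Y=\sum_{s'<s}\mathcal Eu_{s'}.$$
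Both the codimension of $K$ and the dimension of $Y$ are at most $7\dim\mathcal E$. So there is $u_s\in K\setminus Y$. Choose $\varphi_s$ vanishing on $Y$ with $\varphi_s(u_s)=1$.

We obtain $\varphi_s(\mathcal Eu_{s'})=0$ whenever $s\ne s'$. Since $1\in\mathcal E$, this is a marking. For every trajectory it satisfies
$$(1\otimes\pi_s)\,A_{t,t'}\,(1\otimes\pi_{s'})=0\qquad(s\ne s',\ t\ge t'\ge0).\tag{8}$$
Stage $j$ is now chosen. Let the later stages be arbitrary.

**Step 3: the sequence $M_t$ is periodic.** Put $N=N_0\,|\mathrm{GL}(H\otimes U_j)|$. Then $A_{N,0}=1$ and $A_{t+N,0}=A_{t,0}$.

Expand $M_t\cdots M_1$ using (7). Call a factor $C_{t'}\otimes\pi_s\otimes z_{t',s}$ a *directed factor of type $s$*. Its type lies in $\{0,\dots,6\}$. Applying (8) to the leftmost directed factor of a term shows that left multiplication by $1\otimes\pi_7\otimes1$ kills that term. Only the term without directed factors survives. Thus, for $k\ge j$,
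$$(1\otimes\pi_7\otimes1)\,x(t)[k]=\bigl((1\otimes\pi_7)A_{t,0}\otimes1\bigr)\,x(0)[k].$$
The right side is $N$-periodic in $t$.

The $j$-th tensor factor of $\lambda_k$ is $\varphi_7=\varphi_7\pi_7$. Hence every scalar $\lambda_k(x_l(t)[k])$ with $k\ge j$ is $N$-periodic. For $k<j$ this holds by the choice of $N_0$. By (6), the operators $M_t$ depend on the trajectory only through these scalars, so they are $N$-periodic too. Therefore
$$x(qN)=M^q\,x(0)\quad\text{for all }q\ge0,\qquad\text{where }M=M_N\cdots M_1.\tag{9}$$

**Step 4: a uniform bound on the order of $M$.** Work on $V_k^5$ with $k\ge j$. By (8), a term in the expansion of $M_t\cdots M_1$ vanishes if it contains directed factors of two different types. Since $A_{N,0}=1$, it follows that
$$M=1+Y_0+\dots+Y_6,$$
where $Y_s$ is the sum of the terms that contain directed factors, all of type $s$.

For $s\ne s'$ we have $Y_sY_{s'}=0$. Indeed, by periodicity, this product is a sum of terms of mixed type in the expansion of $M_{2N}\cdots M_1$.

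Put $D=\dim(H\otimes U_j)$. Each $Y_s$ is a $D\times D$ matrix over $Z_s$. By (b), its entries generate a unital algebra of dimension at most $p^{2D^2}$. The unital algebra generated by $Y_0,\dots,Y_6$ therefore has dimension at most
$$D'=1+7D^2p^{2D^2}.$$
It contains all positive powers of the invertible operator $M$. So $M$ has order at most $p^{D'}$ on $V_k^5$.

The number $q=(p^{D'})!$ is independent of $x$ and $k$. By (9), $x(qN)[k]=x(0)[k]$ for all $k\ge j$. The same holds for $k<j$, because $N_0$ divides $N$. Thus $\gamma^{qN/\ell}$ fixes every $x\in V^4$. ∎

## 8. The remaining proofs

**Proof of Theorem B.** Enumerate all non-empty positive words in the generators as $\gamma_2,\gamma_3,\dots$. Choose stage $1$ arbitrarily. At each stage $j\ge2$, apply Proposition 7 to $\gamma_j$.

The generators have finite order, so every element of the resulting group $\Lambda$ is represented by a positive word. Thus $\Lambda$ is torsion. It is a just-infinite branch group by Lemma 6 and Proposition 4. For $p\ge11$ it has property (T) by Proposition 2. ∎

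**Proof of Theorem C.** Every countable residually finite group embeds in a finitely generated residually finite group [W, Theorem A]. Every such group embeds in a finitely generated perfect branch group [KS2, Theorem 1.1], which is again residually finite. So we may assume that $G$ is finitely generated and perfect.

Keep $V$, $\Omega$ and $\Lambda$ from Theorem B, with $p\geq 11$. Since $\dim V_k\to\infty$, there is a descending sequence of finite-index normal subgroups $N_k\trianglelefteq G$, with repetitions allowed, such that $\bigcap_kN_k=1$ and $|G/N_k|\le\dim V_k$. Let $G$ act on $V_k$ by the regular representation of $G/N_k$ plus a trivial summand. This gives a faithful representation $\rho$ of $G$ by causal linear maps of $V$.

Adjoin to $\Omega$ the images under $\rho$ of a finite symmetric generating set of $G$, and let $\Gamma_G$ be the resulting group. It has property (T) by Proposition 2. It contains $\Lambda$, so it satisfies the hypotheses of Proposition 4 and is a just-infinite branch group.

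For every unit $r$ of a ring, $\operatorname{diag}(r,r^{-1})$ is a product of elementary matrices. Hence, for $r,r'\in\rho(G)$, the group $\Gamma_G$ contains
$$\bigl[\operatorname{diag}(r,r^{-1},1,1),\ \operatorname{diag}(r',1,r'^{-1},1)\bigr]=\operatorname{diag}([r,r'],1,1,1).$$
As $G$ is perfect, $g\mapsto\operatorname{diag}(\rho(g),1,1,1)$ embeds $G$ in $\Gamma_G$.

It remains to compare profinite completions. Once the earlier letters are fixed, each generator of $\Gamma_G$ acts on the $k$-th letter by an element of $\mathrm{ASL}(X_k)$. So $W_k(\Gamma_G)$ lies in the iterated wreath product of $\mathrm{ASL}(X_1),\dots,\mathrm{ASL}(X_k)$.

Conversely, by the proof of Lemma 6, $\Lambda$ contains all translations and block elementary matrices acting on the $k$-th letter alone. These generate $\mathrm{ASL}(X_k)$. Since $\Lambda$ is layered, $W_k(\Lambda)$ is the whole iterated wreath product. Thus $W_k(\Lambda)=W_k(\Gamma_G)$ for all $k$, and Lemma 3 finishes the proof. ∎

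**Proof of Corollary E.** The construction of the torsion group $\Lambda$ works for every prime $p$. Let $R$ be its finitely generated algebra from Section 6. For $r\in R$, the element
$$E_1(rx_2)E_2(x_1)=\begin{pmatrix}1+r&r\\1&1\end{pmatrix}\oplus 1$$
has some finite order $n\ge1$. The upper left entry of its $n$-th power is a monic polynomial of degree $n$ in $r$, and it equals $1$. So $R$ is algebraic.

The subspace $I=\bigoplus_k\operatorname{End}V_k$ is a proper ideal of $R$. Choose a maximal ideal $J\supseteq I$. Then $R/J$ is finitely generated, simple and algebraic. Since $1-Q_{n-1}\in I$, each matrix algebra $R_n$ embeds unitally in $R/J$. Thus $R/J$ contains arbitrarily large families of non-zero orthogonal idempotents. Such families are linearly independent over its centre. ∎
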